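\documentclass[11pt,reqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\P{\mathbb P}\def\A{\mathbb A}
\def\cC{\mathcal C}\def\cG{\mathcal G}\def\ep{\varepsilon}
\def\Circ{\mathrm{Circ}}\def\CLE{\mathrm{CLE}_4}

\title{Conformal invariance of crossing probabilities and level lines\\ for the height function of square-ice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the crossing probabilities of the level sets of the square-ice height function converge to conformally invariant limits. Jointly at all levels, the crossing events converge to explicit functions of the limiting Gaussian free field. The sign clusters converge to the clusters of the critical Brownian loop soup, and their boundaries converge as curves, the outermost ones to $\CLE$. The one-arm exponent of the zero set is $1/8$.
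\end{abstract}

\section{Introduction}

\subsection{Main results}

A \emph{height function} on $\delta\Z^2$ is an integer-valued function that changes by $\pm1$ along every edge and is even on even vertices. The uniform measure on height functions describes square-ice, the six-vertex model with weights $a=b=c=1$.

A \emph{path} makes nearest-neighbour steps and a \emph{$\times$-path} makes diagonal steps. A \emph{circuit} is a simple closed $\times$-path. The open set enclosed by a circuit is an \emph{even} or \emph{odd domain}, according to the parity of the circuit. We write $\phi_D^b$ for the uniform measure on height functions equal to $b$ on $\partial D$.

A \emph{quad} $Q$ is a closed Jordan domain with piecewise $C^1$ boundary, which is divided into a left, a bottom, a right and a top side. A set \emph{crosses} $Q$ if it contains a continuum in $Q$ joining the left side to the right side. The quad $Q^*$ is obtained by exchanging the two pairs of sides. Let $\cC_{h\in I}(Q)$, resp.\ $\cC^\times_{h\in I}(Q)$, be the event that $Q$ is crossed by a path, resp.\ a $\times$-path, with heights in $I$.

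Duminil-Copin, Harel, Laslier, Raoufi and Ray \cite{DHLRR} obtained the logarithmic variance of $h$ from their main result, a dichotomy for crossing probabilities. Its conclusion \cite[Corollary 1.3]{DHLRR} is that, for $k\ge1$, an even domain $D$, a rectangle $Q\subset D$ and $\delta$ small compared with $Q$,
\begin{equation}\label{eq:B2}
c\le\phi_D^0[\cC_{h\ge k}(Q)]\le1-c,\qquad c\le\phi_D^0[\cC^\times_{h=k}(Q)]\le1-c .
\end{equation}
Here $c>0$ depends only on $k$ and on bounds for the ratios between the sides of $Q$, its distance to $\partial D$, and the diameter of $D$. We replace these bounds by limits.

Let $D$ be a bounded simply connected open set. Let $\Gamma_D$ be the Gaussian free field (GFF) with zero boundary values and Green function $\sim-\frac1{2\pi}\log|x-y|$, and put
\[
\Phi_{D,b}=b+\sigma\Gamma_D,\qquad\sigma^2=6/\pi .
\]
Aru, Lupu and Sep\'ulveda \cite{ALS3} decomposed $\Phi_{D,0}$ into signed \emph{clusters}. These are disjoint compact sets, determined by the field and distributed as the closed clusters of the critical Brownian loop soup with independent fair signs. For $b\ne0$, the field $\Phi_{D,b}$ has a \emph{boundary cluster} $\A$ with the sign of $b$, namely its first passage set to height $0$ \cite{ALS1}. Its \emph{interior clusters} are the clusters of the zero-boundary fields in the components of $D\setminus\A$. For $b=0$ all clusters are called interior. Let $W^+$ and $W^-$ be the subsets of $D$ covered by the positive and by the negative clusters.

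\begin{thm}\label{thm:cross}
Let $D_\delta$ be uniformly bounded even domains converging to $D$ in the Carath\'eodory sense. Let $h\sim\phi^0_{D_\delta}$ and $\Phi=\Phi_{D,0}$. Jointly with the convergence of $h$ to $\Phi$, and jointly over any finite family of quads $Q\subset D$ and integers $k$, the indicators of
\[
\cC_{h>k}(Q),\qquad\cC_{h<k}(Q),\qquad\cC^\times_{h=k}(Q)
\]
converge in law, respectively, to the indicators of
\[
\{W^+(\Phi-k)\text{ crosses }Q\},\quad\{W^-(\Phi-k)\text{ crosses }Q\},\quad\{\text{neither of }W^\pm(\Phi-k)\text{ crosses }Q^*\}.
\]
\end{thm}

The clusters are conformally covariant, so the theorem has the following consequence.

\begin{corollary}
Both probabilities in \eqref{eq:B2} converge, and their limits are conformal invariants of $(D,Q)$. Moreover, $\phi^0_{D_\delta}[\cC^\times_{h=0}(Q)]$ tends to the probability that no cluster of the critical Brownian loop soup in $D$ crosses $Q^*$.
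\end{corollary}

We also determine the limit of the level lines. The \emph{clusters at level $k$} are the connected components of $\{h>k\}$ and of $\{h<k\}$. Such a cluster is \emph{interior} if it contains no vertex of $\partial D_\delta$. The \emph{cell} of a vertex is the closed square whose corners are its four neighbours. The \emph{body} of a cluster is the union of the cells of its vertices of parity $k+1$. The \emph{loops} of a body, or of a continuum cluster, are the boundaries of the components of its complement. The loops of an interior body are circuits of height $k$.

Two collections are $\ep$-close if some partial matching covers all members of diameter larger than $\ep$, preserves signs, and only matches members at distance at most $\ep$. We use the Hausdorff distance for clusters, and the uniform distance up to reparametrisation for loops.

\begin{thm}\label{thm:loops}
Assume in addition that $D$ is a Jordan domain and that $\overline{D_\delta}\to\overline D$ in the Hausdorff sense. Jointly with the field, and jointly in $k$, the interior clusters at level $k$ and all their loops converge in law to the interior clusters of $\Phi-k$ and their loops. In particular, the outer boundaries of the outermost clusters at level $0$ converge as curves to $\CLE$.
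\end{thm}

\begin{corollary}\label{cor:arm}
Let $\Lambda_n$ be increasing even domains of $\Z^2$ whose boundaries are within distance $2$ of $\partial[-n,n]^2$. Then
\[
\phi^0_{\Lambda_n}[\text{a $\times$-path of height $0$ joins the origin to }\partial\Lambda_n]=n^{-1/8+o(1)} .
\]
\end{corollary}

The convergence of the field is an input to this paper, taken from two recent preprints (Theorem~\ref{thm:GFF}). It does not by itself control crossings, which can be sensitive to a microscopic change of $h$. The main difficulty is to exclude places where two large pieces of a cluster nearly touch without being connected nearby.

We overcome it by inserting circuits with the FKG inequality. A circuit of height at least $2$ attaches a given positive path to a first passage set. This shows that discrete clusters accumulate only on continuum clusters of the same sign. A circuit of height $0$ turns two pieces that nearly touch into distinct clusters, whose signs are then independent. If these signs are opposite, $W^+$ and $W^-$ meet, which is impossible. No quantitative four-arm estimate is needed.

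\subsection{Related results and open questions}

The logarithmic bounds of \cite{DHLRR} were extended to the weights $a=b=1$, $1\le c\le2$ in \cite{DKMO,GL}, and Wu \cite{Wu} proved a central limit theorem for square-ice. Convergence to the full-plane GFF was proved in \cite{DKLM} for $\sqrt3\le c\le2$ and in \cite{OAI1} for $0<c\le2$. Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM1} showed that, for $c\ge1$, it implies convergence in simply connected domains. They treat the random-cluster model with $q=4$, which corresponds to $c=2$, in \cite{ADHLM2}.

The description of lattice interfaces as level lines of the GFF goes back to Schramm and Sheffield \cite{SS}. For the metric graph GFF, convergence of clusters is proved in \cite{Lupu,ALS2,ALS3}. We take from \cite{ALS2} the idea of identifying a limit through the uniqueness of first passage sets.

The works closest to Theorem~\ref{thm:loops} concern double random currents \cite{DLQ}, at $c=\sqrt2$, and Ashkin--Teller currents \cite{OAI2}. In \cite{OAI2} the current clusters are shown to converge to two-valued sets of the GFF along the critical Ashkin--Teller line. That line corresponds to $1<c\le2$ and does not contain square-ice. We do not use these results.

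Our theorems are restricted to square-ice and to quads that stay away from the boundary. The boundary cluster is identified only as a set (Proposition~\ref{prop:FPS}). This leaves the following problem open.

\begin{question}
Extend Theorem~\ref{thm:cross} to quads touching $\partial D$, and to the events $\cC_{h>k}$ and $\cC^\times_{h=k}$ when $1<c\le2$.
\end{question}

\paragraph{Organisation of the paper.} Section~\ref{sec:pre} collects the lattice estimates and the properties of continuum clusters. Section~\ref{sec:lim} compares discrete and continuum clusters. Section~\ref{sec:proofs} deduces the results stated above.

\section{Preliminaries}\label{sec:pre}

Replacing $h$ by $h-k$, and exchanging the words even and odd when $k$ is odd, we may work at level $0$ with an arbitrary boundary value $b\in\Z$. All statements about level $0$ will also be used at other levels in this way.

A \emph{box} is an open square with sides parallel to the axes, and $tB$ is the concentric dilate of $B$. A circuit \emph{in} an annulus always goes around it. We view $h$ as constant on the square of side $\delta$ centred at each vertex, and write $(h,f)=\int hf$. Convergence of fields means convergence in law of finitely many such pairings, with $f$ smooth and compactly supported in the limiting domain.

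\subsection{Monotonicity and Markov properties}

For a bounded open set $V$, let $\phi^m_V$ be the uniform measure under which all vertices outside $V$ with the parity of $m$ have height $m$. This extends the notation for domains. We use the following facts from \cite[Section 2.1]{DHLRR}.
\begin{itemize}
\item[(P1)] If $h$ is prescribed on a set of vertices, increasing functions of $h$ are positively correlated. The law of $h$ increases with the prescribed values.
\item[(P2)] Suppose that at each vertex of a set we prescribe either a positive value of $h$ or a value of $|h|$. Then increasing functions of $|h|$ are positively correlated. The law of $|h|$ increases when prescribed absolute values are raised, when they are replaced by positive values at least as large, and when a prescription $h=0$ is removed. In particular, $|h|$ under $\phi_V^0$ increases with $V$.
\item[(P3)] Given $|h|$, the interior clusters have independent fair signs.
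\end{itemize}

For $b\neq0$, the \emph{boundary cluster} under $\phi_D^b$ is the union of the clusters meeting $\partial D$ and of all vertices outside $D$. The cells in its body are connected through their sides. Hence the components of the complement of the body, called \emph{holes}, are even domains, and their boundaries have height $0$. Given the body and the heights on it, the holes carry independent fields with zero boundary values. Likewise, the outermost circuit of a prescribed kind is determined by the heights on and outside it, and symmetrically for the innermost one.

We also use two forms of planar duality, for $m$ even (see \cite[Section 2.2]{DHLRR}). If no path with $h<m$ crosses an annulus, then an even circuit with $h\ge m$ goes around it, within distance $2\delta$. Between two nested even circuits, one with $h\ge m$ and one with $h\le m$, there is a circuit with $h=m$. Both follow by taking outer boundaries of bodies at level $m$.

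The following theorem is our input on the field.

\begin{thm}[\cite{OAI1,ADHLM1}]\label{thm:GFF}
If domains $U_\delta$ with the parity of $m$ converge to a bounded simply connected set $U$ in the Carath\'eodory sense, then $h$ under $\phi^m_{U_\delta}$ converges to $\Phi_{U,m}$.
\end{thm}

This is the theorem ``Scaling limit in even domains'' of \cite[Section 1.4]{ADHLM1}, with no marked points and $\Delta=1/2$. Its hypothesis, the convergence of the full-plane correlations of increments, is \cite[Theorem 1.1(3)]{OAI1} with $c=1$.

\subsection{Crossing estimates}

\begin{lemma}\label{lem:RSW}
\begin{enumerate}[label=(\roman*)]
\item For $t>1$ and even $j\ge2$ there is $c>0$ with the following property. If $B$ is a box of side at least $\delta/c$ and $V\supset tB\setminus\overline B$, then with $\phi_V^0$-probability at least $c$ this annulus contains an even circuit with $h\ge j$.
\item For a box $\Lambda$ and $\ep>0$ there is $c>0$ such that, for small $\delta$ and every $V\subset\Lambda$, all clusters have diameter less than $\ep$ with $\phi_V^0$-probability at least $c$.
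\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a cyclic chain of boundedly many rectangles whose crossings together go around the annulus. Choose each of them well inside an even domain contained in the annulus. By \eqref{eq:B2} and (P2), each rectangle is crossed by a path with $|h|>j$ with probability bounded below. By symmetry the same holds for $h>j$, and by (P1) it holds for all rectangles simultaneously. The even vertices on or next to the resulting closed path contain the required circuit.

(ii) Fix an even domain $\Lambda'$ approximating $2\Lambda$. By (P2), $|h|$ under $\phi_V^0$ is dominated by $|h|$ under $\phi^2_{\Lambda'}$. Under the latter measure, \eqref{eq:B2} applied to $2-h$ bounds from below the probability of a $\times$-crossing of height $0$ of any fixed rectangle. By (P2), finitely many such crossings occur together with probability bounded below. They can be chosen to form a grid of mesh $\ep/4$ covering $\Lambda$.
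\end{proof}

The two-step comparison in the next proof comes from \cite[Section 4.3]{DHLRR}.

\begin{lemma}\label{lem:wall}
There are $C,\alpha>0$ such that the following holds. Suppose that the even vertices outside $V$ form a $\times$-connected set, and that $w$ is within distance $r\ge\delta$ of one of them. Then
\[
\phi_V^0[\text{a cluster meets both }B(w,r)\text{ and }B(w,R)^c]\le C(r/R)^\alpha .
\]
\end{lemma}

\begin{proof}
It suffices to treat positive clusters. Between the radii $Cr$ and $R$, place disjoint square annuli $A_s$ of ratio $2$ around $w$, in number of order $\log(R/r)$. Let $E_s$ be the event that $A_s$ contains an even circuit with $|h-2|\ge2$. Such a circuit passes through a vertex outside $V$, and $h-2$ has constant sign along it. So it has $h\le0$ and blocks positive paths.

Condition on $|h-2|$ at the even vertices of $V\setminus A_s$. By (P2) for $2-h$, the probability of $E_s$ is smallest when all these vertices have height $2$. In that case it is at least the probability of a circuit of height $0$ in $A_s$. By (P2) for $h$, this is at least the probability of the same event under $\phi^2_{A_s}$. The latter is bounded below by Lemma~\ref{lem:RSW}(i) and duality. Multiplying over $s$ gives the result.
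\end{proof}

Let $\Circ_m(A)$ be the event that the annulus $A$ contains a circuit of height $m$. Define $\Circ_{\ge m}(A)$ and $\Circ_{\le m}(A)$ similarly, using even circuits.

\begin{lemma}\label{lem:insert}
Let $\P=\phi^b_{D_\delta}$, where $D_\delta\to D$ are uniformly bounded. Let $B$ be a box with $t\overline B\subset D$, where $t>1$, and let $m$ be even. For every $\theta>0$ there is $c>0$ such that, for small $\delta$ and every $\sigma$-field $\cG\subset\sigma(h|_B)$,
\[
\P\big[\,\P[\Circ_m(tB\setminus\overline B)\mid\cG]\ge c\,\big]\ge1-\theta .
\]
\end{lemma}

\begin{proof}
We first show that, for fixed $\ep$ and small $\delta$,
\begin{equation}\label{eq:tail}
\P[\text{some path of diameter at least $\ep$ has }|h-b|>2j]\le2(1-c_\ep)^j .
\end{equation}
Let $V_0=D_\delta$, and for $j\ge1$ let $V_j$ be the union of the holes of the boundary cluster of $h-b-2j$. These sets decrease, and a path with $h>b+2j$ lies in $V_j$. Given $V_j$, the field $h-b-2j$ has zero boundary values in $V_j$. The boundary of any component of $V_{j+1}$ lies in one cluster of this field. By Lemma~\ref{lem:RSW}(ii), $V_j$ therefore has a component of diameter at least $\ep$ with probability at most $(1-c_\ep)^j$. Symmetry gives \eqref{eq:tail}.

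Now split the annulus $A=tB\setminus\overline B$ into three concentric annuli. By \eqref{eq:tail} there is an even $M>|m|$ such that, with probability at least $1-\theta$, the inner and the outer annulus both contain even circuits with $h\ge-M$. Condition on the innermost such circuit in the former, on the outermost one in the latter, and on all heights not lying between them. By (P1) we may lower the boundary values to $-M$. By Lemma~\ref{lem:RSW}(i), the middle annulus then contains an even circuit with $h\ge m$ with probability at least some $c>0$. Thus, for every event $E$ determined by $h|_B$,
\begin{equation}\label{eq:insert}
\P[E\cap\Circ_{\ge m}(A)]\ge c\,(\P[E]-\theta).
\end{equation}
The same holds for $\Circ_{\le m}$. Apply \eqref{eq:insert} in the inner half of $A$, and then its analogue for $\Circ_{\le m}$ in the outer half, with error $c\theta$. By duality, \eqref{eq:insert} holds for $\Circ_m(A)$, with $2\theta$ in place of $\theta$ and a new constant $c$. Taking $E=\{\P[\Circ_m(A)\mid\cG]<c/2\}$ gives $\P[E]\le4\theta$, and $\theta$ was arbitrary.
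\end{proof}

\subsection{Clusters of the Gaussian free field}

We use the following known results.
\begin{itemize}
\item[(G1)] \cite[Theorems 1, 2 and Section 3]{ALS3}. The clusters of $\Phi_{D,0}$ are disjoint continua in $D$ of zero area. Together with their signs, they are conformally covariant measurable functions of the field. Their loops are Jordan curves. Finitely many clusters and loops have diameter above any given $\ep$. The outer boundaries of the outermost clusters form a $\CLE$.
\item[(G2)] \cite[Theorem 4.3 and Proposition 4.5]{ALS1}. Let $b>0$ and $\Phi=\Phi_{D,b}$. Let $A\subset\overline D$ be a random connected closed set containing $\partial D$. Suppose that $\Phi=\nu+\Phi^A$, where $\nu$ is a positive measure carried by $A$ and where, given $(A,\nu)$, the field $\Phi^A$ has the law of $\sigma\Gamma_{D\setminus A}$, independently in each component. Then $A=\A$ almost surely. The set $\A$ has these properties and is a function of $\Phi$.
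\item[(G3)] The GFF on the metric graph of $2^{-n}\Z^2\cap D$, with boundary value $b$, converges to $\Phi_{D,b}$ after normalisation. If $b=0$, its $j$-th largest sign cluster and the sign of that cluster converge jointly with it, for every $j$, to those of $\Phi_{D,0}$ \cite[Theorem 3]{ALS3}. If $b>0$, its boundary cluster converges jointly with it to $\A$ \cite[Section 4]{ALS2}. Sets converge in the Hausdorff sense.
\end{itemize}

By Sierpi\'nski's theorem, a continuum covered by countably many disjoint closed sets lies in one of them \cite[\S47]{Kur}. We need the following variant.
\begin{itemize}
\item[(S)] Let $\beta$ be a continuum and $O$ an open set. Suppose that $\beta\cap O$ is covered by countably many disjoint closed sets, and that $\beta$ meets one of them, $K$, which is a compact subset of $O$. Then $\beta\subset K$.
\end{itemize}
Indeed, otherwise there is a compact neighbourhood $N\subset O$ of $K$ that does not contain $\beta$. The component of $\beta\cap N$ through a point of $K$ reaches $\partial N$, which contradicts Sierpi\'nski's theorem.

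A curve is \emph{tangent} to an arc if at some time it meets the interior of the arc and, during a neighbourhood of that time, stays weakly on one side of it.

\begin{lemma}\label{lem:tangent}
Almost surely, no loop of $\Phi_{D,0}$ passes through a given point, and none is tangent to a given $C^1$ arc $\ell\subset D$.
\end{lemma}

\begin{proof}
The law of the loops is invariant under the conformal automorphisms of $D$. These act transitively and the loops have zero area, which gives the first claim.

Near a given point of $\ell$, choose a one-parameter group $(g_t)$ of automorphisms whose orbits are transverse to $\ell$. Then $(s,t)\mapsto g_t(\ell(s))$ is a local chart. If a loop is tangent to $g_t(\ell)$ in this chart, then $t$ is a local extreme value of its second coordinate. Countably many continuous functions have countably many local extreme values. So tangency in the chart has probability zero for almost every $t$, and hence, by invariance, for $t=0$.
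\end{proof}

The next lemma says that $W^\pm$ are given by one local rule, which does not depend on the domain or on the boundary value.

\begin{lemma}\label{lem:local}
For each box $B$ there are measurable maps $\Psi_B^\pm$, from fields on $2B$ to closed subsets of $\overline B$, with the following property. Let $\Phi=\Phi_{D,b}$, for any $D$ and $b$, and abbreviate $\Psi^\pm_B=\Psi_B^\pm(\Phi|_{2B})$. Almost surely, for rational boxes with $3\overline B\subset D$:
\begin{enumerate}[label=(\alph*)]
\item $B\cap\Psi_B^\pm\subset W^\pm$, and each point of $W^\pm$ lies in $\Psi^\pm_B$ for all sufficiently small $B$ containing it;
\item if $b>0$, then $B\cap\A\subset\Psi_B^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S^\pm$ be the union of $\partial B$ and of the parts in $B$ of the clusters of sign $\pm$ that are not contained in $B$. Define $S_n^\pm$ in the same way for the metric graph field $\varphi_n$. The sets $S_n^\pm$ are determined by $\varphi_n|_{\overline B}$. When $b=0$, Lemma~\ref{lem:tangent} shows that no cluster contained in $\overline B$ touches $\partial B$. So (G3) gives
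\begin{equation}\label{eq:Sn}
(\varphi_n,S_n^\pm)\to(\Phi,S^\pm)\quad\text{in law, when }b=0 .
\end{equation}

Consider first the reference field $\Phi_{3B,0}$. Use the Markov property to write $\varphi_n=\varphi_n'+\varphi_n''$, where $\varphi_n''$ is a zero-boundary field on $3B\setminus\frac32\overline B$, independent of $(\varphi_n',S^\pm_n)$. In the limit, $\Phi=\Phi'+\Phi''$ with $\Phi''$ independent of $(\Phi',S^\pm)$. Since $S^\pm$ is a function of $(\Phi',\Phi'')$, it is a function of $\Phi'$ alone, and hence of $\Phi|_{2B}$. Call this function $\Psi^\pm_B$.

For general $(D,b)$, the restriction of $\varphi_n$ to $3B$ is the sum of the reference field and of an independent harmonic function $u_n$. Let $\chi$ be a smooth cutoff, compactly supported in $3B$ and equal to $1$ near $2\overline B$. The Dirichlet energies of $\chi u_n$ are tight. By the Cameron--Martin formula, the laws of $\varphi_n|_{2B}$ are therefore contiguous with respect to the reference laws. Likewise, the law of $\Phi|_{2B}$ is absolutely continuous with respect to the reference law. Approximating $\Psi_B^\pm$ in probability by continuous functions of finitely many pairings, we obtain
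\[
(\varphi_n,S_n^\pm)\to(\Phi,\Psi_B^\pm(\Phi|_{2B}))\quad\text{in law, for every }(D,b).
\]
For $b=0$, comparison with \eqref{eq:Sn} gives $\Psi^\pm_B=S^\pm$, and hence (a). For $b>0$, the part in $B$ of the metric graph boundary cluster lies in $S_n^+$, so (G3) gives (b).

It remains to prove (a) for $b\neq0$, say $b>0$. For $b=0$ we have, almost surely,
\[
B'\cap\Psi_B^\pm\subset\Psi_{B'}^\pm\quad\text{if }B'\subset B,\qquad\qquad B\cap B'\cap\Psi_B^+\cap\Psi_{B'}^-=\emptyset\quad\text{for all }B,B' .
\]
Each relation involves the field on a compact subset of $D$ only, so it holds for every $b$ by absolute continuity. The second relation and (b) give (a) at the points of $\A$. At a point in a component $O$ of $D\setminus\A$, the first relation allows us to use only boxes with $3\overline B\subset O$. For these we apply the case $b=0$ to $\Phi|_O$.
\end{proof}

Write a quad as $Q=q([0,1]^2)$, where $q$ is a homeomorphism from a neighbourhood of the square into $D$. Put $Q_t=q([-t,1+t]\times[t,1-t])$, which is harder to cross than $Q$ when $t>0$.

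\begin{lemma}\label{lem:stable}
For every $b$ and every quad $Q\subset D$, almost surely, if $W^\pm(\Phi_{D,b})$ crosses $Q$ then it crosses $Q_t$ for some $t>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:local}, the statement concerns only the field near $Q$. By absolute continuity we may assume $b=0$. By Lemma~\ref{lem:tangent}, no loop is tangent to $\partial Q$ or passes through one of its marked or non-smooth points.

Let $J$ be a loop, and let $O,O'$ be the two components of its complement, in either order. We claim that either $O$ crosses $Q^*$, or $O'$ crosses $Q_t$ for all small $t>0$.

Suppose that $J$ crosses $Q$, and take a minimal subarc that does so. Since there is no tangency, this subarc avoids the top and the bottom, and it can be prolonged strictly beyond the left and right sides. Curves in $O'$ that are uniformly close to the prolonged arc cross $Q_t$ for small $t$. Similarly, if $J$ crosses $Q^*$, then so does $O$. If $J$ crosses neither, then $Q\setminus J$ contains paths crossing $Q$ and $Q^*$. These paths meet, so both lie in $O$ or both lie in $O'$. As $O'$ is open, the claim follows.

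Suppose now that $W^\pm$ crosses $Q$ but no $Q_t$ with $t>0$. By Sierpi\'nski's theorem, one cluster $K$ crosses $Q$. For each $t>0$, some component of the complement of $K$ crosses $(Q_t)^*$. Only finitely many components are large enough to do so, so the same component $O$ works along a sequence $t\downarrow0$. Apply the claim to $J=\partial O$. The first alternative contradicts the fact that $K$ crosses $Q$. The second contradicts the fact that $O$ crosses $(Q_t)^*$.
\end{proof}

\section{The scaling limit of the sign clusters}\label{sec:lim}

Fix $b\in\Z$ and domains $D_\delta\to D$ with the parity of $b$, all well inside a box $\Lambda$. Let $h$ have law $\P=\phi^b_{D_\delta}$. Closed sets are restricted to $\overline\Lambda$. For rational $\ep>0$, let $T^\pm_{\delta,\ep}$ be the union of $\partial\Lambda$ and of the bodies of the clusters of sign $\pm$ with diameter at least $\ep$.

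By Theorem~\ref{thm:GFF} and Skorokhod's theorem, we may pass to a subsequence and choose a coupling in which, almost surely, $h\to\Phi=\Phi_{D,b}$ on a countable dense family of test functions and $T^\pm_{\delta,\ep}\to T_\ep^\pm$ in the Hausdorff sense. We shall freely add countably many tight variables to this list. Doing so does not change the joint law of the limits already defined.

One remark is used repeatedly. Suppose that $U_\delta\subset D_\delta$ is a random domain, that $h|_{U_\delta}$ has conditional law $\phi^m_{U_\delta}$, and that $U_\delta\to U$ in the Carath\'eodory sense with respect to a fixed point of $D$. By Theorem~\ref{thm:GFF}, given $U$, the field $\Phi|_U$ has the law of $\Phi_{U,m}$. Lemma~\ref{lem:local}(a) then gives
\begin{equation}\label{eq:compat}
W^\pm(\Phi)\cap U=W^\pm(\Phi|_U).
\end{equation}

\subsection{The boundary cluster}

\begin{prop}\label{prop:FPS}
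Let $b\ge1$, and let $A$ be the limit of the body $A_\delta$ of the boundary cluster. Then $A\cap D=\A\cap D$ almost surely.
\end{prop}

\begin{proof}
\emph{Step 1: $A\cap D$ has zero area.} Fix $z\in D$ and put $(V_0,m_0)=(D_\delta,b)$. Let $V_{j+1}$ be the inside of the outermost circuit in $V_j$ that surrounds $z$, has the parity of $b$, and has $|h-m_j|\ge2$. This circuit has constant height $m_{j+1}=m_j\pm2$. By symmetry, the increments of $(m_j)$ are independent and fair given the domains.

Suppose that $V_j\supset B(z,d)$, and consider disjoint annuli of ratio $2$ around $z$ in this ball. Condition on $|h-m_j|$ at the vertices of parity $b$ outside one of them. By (P2) and Lemma~\ref{lem:RSW}(i), this annulus contains a circuit with $|h-m_j|\ge2$ with probability at least $c$. Hence, for fixed $N$,
\[
\lim_{r\to0}\liminf_{\delta\to0}\P[V_N\text{ exists and contains }B(z,r)]=1 .
\]
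A circuit of height at most $0$ blocks the boundary cluster. So $\P[z\in A]$ is at most the probability that a simple random walk with steps $\pm2$, started at $b$, stays positive for $N$ steps. This tends to $0$ as $N\to\infty$, and Fubini's theorem concludes the step.

\smallskip
\emph{Step 2: the field in the holes.} Fix realisations $A_\delta\to A$ such that $A\cap D$ has zero area. Let $h'$ consist of independent zero-boundary fields in the holes, extended by $0$. We show that $h'\to\sigma\Gamma_{D\setminus A}$ against test functions in $C_c^\infty(D)$.

Let $O$ be a component of $D\setminus A$. The hole containing a given point of $O$ converges to $O$, so $h'|_O\to\Phi_{O,0}$ by Theorem~\ref{thm:GFF}.

Next let $f,f'\ge0$ be supported in distinct components $O,O'$. We claim that, with probability tending to $1$, no cluster of $h'$ meets both supports. This is clear if they lie in different holes, so suppose that they lie in the same hole. Uniformise it by the unit disc, sending a fixed point of $O$ to the origin. The image of the support of $f$ stays in a compact set. The image of the support of $f'$ has bounded hyperbolic diameter and leaves every compact set, so its Euclidean diameter tends to $0$. By Wolff's lemma \cite[Proposition 2.2]{Pom}, a crosscut of the hole of diameter $o(1)$ separates the two supports. Both supports are at positive distance from $A$, so Lemma~\ref{lem:wall} proves the claim.

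Flipping all clusters that meet the support of $f'$ now shows that any limit $(X,X')$ of $((h',f),(h',f'))$ has the same law as $(X,-X')$. Thus $X$ and $X'$ are uncorrelated. By (P1), the limits of pairings with nonnegative test functions are associated. Uncorrelated groups of associated variables are independent \cite{New}. So the limits in distinct components are jointly independent.

It remains to show that no part of $h'$ concentrates near $A$. For a test function $g$, let
\[
N(g)=\sum_C\big(|h|\mathbf 1_C,\,g\big)^2,
\]
where the sum is over clusters. For $g\ge0$ this is an increasing function of $|h|$. Let $\bar g\ge|g|$ be a test function in $\Lambda$, and let $\Lambda_\delta$ be an even domain approximating $\Lambda$. By (P3), pairings are Rademacher sums given $|h|$. Chebyshev's inequality, (P2) and the Paley--Zygmund inequality give, for $a>0$,
\begin{align*}
\P[|(h',g)|>a]&\le a+\phi^0_{\Lambda_\delta}[N(\bar g)>a^3]\\
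&\le a+6\,\phi^0_{\Lambda_\delta}\big[|(h,\bar g)|>\tfrac12a^{3/2}\big].
\end{align*}
By Theorem~\ref{thm:GFF}, the last term has a small limit when $\bar g$ is bounded and its support has small area. The analogous bound for $\Gamma_{D\setminus A}$ follows from monotonicity of the Green function. Any $f\in C_c^\infty(D)$ is the sum of a test function in $D\setminus A$ and of such a function $g$, with $|g|\le\|f\|_\infty$. This completes the step.

\smallskip
\emph{Step 3: identification.} Write $h=\nu_\delta+h'$, where $\nu_\delta\ge0$ is the restriction of $h$ to the boundary cluster. For $f\ge0$ the variable $(\nu_\delta,f)$ has mean $b\int f$, so it is tight. In the limit, $\nu_\delta$ becomes a positive measure $\nu$ carried by $A$. By Step 2, given $(A,\nu)$, the field $\Phi-\nu$ has the law of $\sigma\Gamma_{D\setminus A}$. Since $A\cap\overline D$ is connected and contains $\partial D$, (G2) applies.
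\end{proof}

\subsection{Large discrete clusters and continuum clusters}

\begin{prop}\label{prop:sets}
Almost surely, the following hold.
\begin{enumerate}[label=(\roman*)]
\item $T^\pm_\ep\cap D\subset W^\pm$ for every $\ep$.
\item If $K$ is a cluster of $\Phi$ with sign $\pm$, every compact subset of $K\cap D$ is contained in some $T_\ep^\pm$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) By symmetry we consider the sign $+$. Suppose that $x\in T_\ep^+\cap D$ does not lie in $W^+$. Choose a rational box $B\ni x$ with $6\overline B\subset D$ and $\operatorname{diam}(6B)<\ep/2$. By Lemma~\ref{lem:local}(a), $x\notin\Psi_B^+$. So there is a rational box $B_0\ni x$ with $\overline B_0\subset B\setminus\Psi_B^+$.

Consequently, if (i) fails with positive probability, there are deterministic boxes $B_0,B$ and $p>0$ such that the events
\[
E=\{\Psi_B^+(\Phi|_{2B})\cap\overline B_0=\emptyset\},\qquad X_\delta=\{\text{a positive path joins $B_0$ to the outside of }6B\}
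\]
satisfy $\liminf\P[E\cap X_\delta]\ge p$. Let $F_\delta=\Circ_{\ge2}(5B\setminus4\overline B)$. Let $c\le1$ be given by Lemma~\ref{lem:insert} for this annulus, with $m=2$ and $\theta=p/4$.

Since $E$ is determined by $\Phi|_{2B}$, it can be approximated by a continuity event for finitely many pairings in $2B$. So there are events $E_\delta$, determined by $h|_{2B}$, with $\limsup\P[E_\delta\triangle E]\le cp/4$. Given $h|_{2B}$, the increasing events $X_\delta$ and $F_\delta$ are positively correlated by (P1). Hence
\[
\P[E_\delta\cap X_\delta\cap F_\delta]\ge c\,(\P[E_\delta\cap X_\delta]-p/4),
\]
and therefore
\begin{equation}\label{eq:EXF}
\liminf\P[E\cap X_\delta\cap F_\delta]\ge cp/4 .
\end{equation}

We now define nested domains containing $4B$, stopping as soon as one of them fails to exist. If $b\ge1$, let $O_0=D_\delta$. If $b\le0$, let $O_0$ be the hole of the boundary cluster of $h-2$ that contains $4B$. Given $O_j$, let $O_j'$ be the hole containing $4B$ of the boundary cluster of $h$ in $O_j$. Then let $O_{j+1}$ be the hole containing $4B$ of the boundary cluster of $h-2$ in $O_j'$.

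Given $O_j$, the field in it has law $\phi^m_{O_j}$ with $m\in\{b,2\}$ positive. Given $O'_j$, the field in it has law $\phi^0_{O'_j}$, and $O_{j+1}$ can exist only if this field has a cluster surrounding $4B$. By Lemma~\ref{lem:RSW}(ii), $O_j$ exists with probability at most $(1-c')^j$, for some $c'>0$ independent of $\delta$.

On $F_\delta$, let $\ell$ be a circuit realising this event. A cluster of $\{h<2\}$ cannot cross $\ell$, so $\ell\subset\overline{O_0}$. If $\ell\subset\overline{O_j}$ and $\ell$ is not in the boundary cluster of $h$ in $O_j$, then $\ell$ lies in $O_j'$, and hence in $\overline{O_{j+1}}$. So $\ell$ belongs to the boundary cluster of some $O_j$. On $X_\delta$, a positive path joins $B_0$ to $\ell$, so this boundary cluster meets $B_0$.

By \eqref{eq:EXF} and the tail bound on $j$, there is a fixed $j$ for which the following has positive probability: $E$ occurs, $O_j$ exists and converges to a domain $O\supset4B$, and the limit of its boundary cluster meets $\overline B_0$. Apply Proposition~\ref{prop:FPS} conditionally on $O$. It shows that the first passage set of $\Phi|_O$ meets $\overline B_0$. Lemma~\ref{lem:local}(b), applied to $\Phi|_O$, then gives $\Psi_B^+(\Phi|_{2B})\cap\overline B_0\ne\emptyset$. This contradicts $E$.

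\smallskip
(ii) Fix a rational box $B$ with $\overline B\subset D$. Let $A_\delta$ now be the union of the bodies of all clusters whose body is not contained in $B$, and let $A$ be its limit. The cells in $A_\delta$ are connected through their sides. As for the boundary cluster, the components of the complement of $A_\delta$ in $B$ are even domains, which conditionally carry fields with zero boundary values. So \eqref{eq:compat} holds, with $m=0$, for each component $O$ of $B\setminus A$.

Let $K$ be a cluster of $\Phi$ that meets $O$. Then $K\cap O$ is covered by the clusters of $\Phi|_O$, which are disjoint compact subsets of $O$. By (S), $K\subset O$.

Thus, if $K\not\subset B$, then $K\cap B\subset A$. Each $x\in K\cap B$ is then a limit of points of discrete clusters of diameter at least $\frac12\operatorname{dist}(x,\partial B)$. Covering a compact subset of $K\cap D$ by finitely many small boxes, we find that it lies in $T_\ep^+\cup T_\ep^-$ for some $\ep$. The sign is that of $K$, by (i) and because $W^+\cap W^-=\emptyset$.
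\end{proof}

\subsection{Absence of pinch points}

\begin{prop}\label{prop:pinch}
The coupling can be chosen so that the following holds almost surely. For every compact $S\subset D$ and all $\ep,r>0$ there is $\eta>0$ such that, for small $\delta$, any two vertices of $S$ that are within distance $\eta$ and belong to clusters of diameter at least $\ep$ are joined by a path of nonzero height and of diameter at most $r$.
\end{prop}

\begin{proof}
Fix a rational box $B$ with $6\overline B\subset D$. Call a vertex of $2B$ an \emph{arm point} if a path of nonzero height joins it to the outside of $3B$.

Let $G_\eta$ be the event that two arm points within distance $\eta$ belong to distinct clusters. It depends only on $|h|$. On $G_\eta$, choose such a pair as a function of $|h|$. By (P3), the two clusters have opposite signs with conditional probability $1/2$. Hence, for an $\ep'>0$ depending only on $B$,
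\begin{equation}\label{eq:flip}
\lim_{\eta\to0}\limsup_{\delta\to0}\P[G_\eta]\le2\,\P[T^+_{\ep'}\cap T^-_{\ep'}\cap2\overline B\neq\emptyset]=0 ,
\end{equation}
where the last equality is Proposition~\ref{prop:sets}(i).

Let $H_\eta$ be the event that two arm points within distance $\eta$ are not joined by a path of nonzero height in $6B$. Put $F=\Circ_0(5B\setminus4\overline B)$. Then $H_\eta\cap F\subset G_\eta$.

Let $\cG$ be generated by $|h|$ on $4B$. The set of arm points is $\cG$-measurable. So, given $\cG$, both $H_\eta$ and $F$ are decreasing in $|h|$. By (P2), applied to $-h$ if $b<0$, and by Lemma~\ref{lem:insert}, for each $\theta>0$ there is $c>0$ such that, for small $\delta$ and all $\eta$,
\[
\P[G_\eta]\ge\mathbb E\big[\P[H_\eta\mid\cG]\,\P[F\mid\cG]\big]\ge c\,(\P[H_\eta]-\theta).
\]
Together with \eqref{eq:flip}, this gives $\lim_{\eta\to0}\limsup_{\delta\to0}\P[H_\eta]=0$.

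Add the variables $\eta_\delta(B)=\min\{1,\inf\{\eta:H_\eta\text{ occurs}\}\}$, for all rational $B$, to the coupling. Their limits are almost surely positive. To conclude, cover $S$ by finitely many boxes $B$ with $6\overline B\subset D$ and $\operatorname{diam}(6B)<\min\{\ep,r\}/2$.
\end{proof}

\begin{corollary}\label{cor:shadow}
Almost surely, for every continuum $\beta\subset W^\pm$ and every $r>0$, and for small $\delta$, some connected set of vertices of sign $\pm$ is within Hausdorff distance $r$ of $\beta$. If $\beta$ is a closed curve, this set can be taken to be a closed path within uniform distance $r$ of $\beta$.
\end{corollary}

\begin{proof}
The continuum $\beta$ lies in a single cluster, so $\beta\subset T^\pm_\ep$ for some $\ep$ by Proposition~\ref{prop:sets}(ii). Take a finite, sufficiently fine chain of points along $\beta$. Approximate these points by vertices of large clusters of sign $\pm$, and join consecutive vertices using Proposition~\ref{prop:pinch}.
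\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

We work in the coupling of Section~\ref{sec:lim}, with $b=-k$. All the limits found below are functions of the field. They therefore do not depend on the subsequence, and the convergence is automatically joint over quads and levels.

\subsection{Crossing events}

\begin{proof}[Proof of Theorem~\ref{thm:cross}]
Suppose that $W^\pm$ crosses $Q$. By Lemma~\ref{lem:stable}, it crosses some $Q_t$ with $t>0$. By Corollary~\ref{cor:shadow}, a path of sign $\pm$ crosses $Q_{t/2}$, and hence $Q$, for small $\delta$.

Suppose that $W^\pm$ does not cross $Q$. Then there is $t>0$ such that, for small $\delta$, no path of sign $\pm$ crosses $Q_{-t}$. Otherwise, a Hausdorff limit of such paths as $t,\delta\to0$ would be a continuum in some $T_\ep^\pm$ that crosses $Q$, contradicting Proposition~\ref{prop:sets}(i). This proves the convergence of the first two indicators.

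For the third, apply the above to $Q^*$. A path of nonzero height crossing $Q^*$ prevents a $\times$-crossing of $Q$ at height $0$. Conversely, if there is no such $\times$-crossing, some curve crosses $Q^*$ while avoiding all diagonals whose two endpoints have height $0$. Following the cells that it visits gives a path of nonzero height within distance $2\delta$ of it. For small $\delta$, this path crosses $(Q^*)_{-t}$. If neither $W^+$ nor $W^-$ crosses $Q^*$, this is excluded for some $t>0$.
\end{proof}

The proof also shows that the limit is unchanged if the quads are perturbed by $o(1)$. The lattice conventions for rectangles in \cite{DHLRR} thus give the same limits.

\subsection{Clusters and loops}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
\emph{Step 1: clusters.} Let $C\subset\overline D$ be a subsequential limit of bodies of interior clusters $C_\delta$ of diameter at least $\ep$ and of a given sign. Apply Lemma~\ref{lem:wall} in $D_\delta$ if $b=0$, and in the union of the holes of the boundary cluster otherwise. It shows that, almost surely, no such limit contains any point of a fixed countable dense subset of $\partial D$. A nondegenerate continuum in the Jordan curve $\partial D$ contains an arc, so $C$ meets $D$.

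By Propositions~\ref{prop:FPS} and~\ref{prop:pinch}, $C$ does not meet $\A\cap D$ when $b\ne0$. By Proposition~\ref{prop:sets}(i) and (S), $C$ is contained in one interior cluster $K$ of the same sign.

Conversely, let $K$ be an interior cluster of $\Phi$. By Proposition~\ref{prop:sets}(ii), $K\subset T_\ep^\pm$ for all small $\ep$. Since $K$ is connected, Proposition~\ref{prop:pinch} shows that all clusters of diameter at least $\ep$ coming sufficiently close to $K$ coincide when $\delta$ is small. Call this cluster $C_\delta$. It is interior, by Proposition~\ref{prop:FPS}. Every subsequential limit of its body contains $K$, and so equals $K$ by the previous paragraph. This gives the required matching of clusters.

\smallskip
\emph{Step 2: loops.} Let the bodies $C_\delta$ converge to $K$. By Proposition~\ref{prop:pinch}, they are uniformly locally connected: for every $r>0$ there is $\eta>0$ such that, for small $\delta$, any two points of $C_\delta$ within distance $\eta$ are joined in $C_\delta$ by a continuum of diameter at most $r$. The complement of any component of $C_\delta^c$ inherits this property.

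Let $O$ be a component of $K^c$, and let $O_\delta$ be the component of $C_\delta^c$ containing a fixed point of $O$. Then $O_\delta\to O$ in the Carath\'eodory sense. By Corollary~\ref{cor:shadow}, each loop of $K$ is uniformly approximated by closed paths in $C_\delta$. Comparing winding numbers, we see that distinct components $O$ give distinct components $O_\delta$, and that bounded ones give bounded ones.

By \cite[Corollary 2.4]{Pom}, Carath\'eodory convergence and uniform local connectedness of the complements imply that the Riemann maps converge uniformly on the closed disc. For the unbounded component, we first invert about a point of a bounded one. Thus $\partial O_\delta\to\partial O$ as curves.

It remains to check that there are no other large loops. Let $U$ be a bounded component of $C_\delta^c$, with diameter $d$ and inradius $\rho<\eta/2$, where $\eta$ corresponds to $r$. Take $a,a'\in\partial U$ with $|a-a'|=d$. They divide $\partial U$ into two arcs. The perpendicular bisector of $[a,a']$ contains a crosscut of $U$ joining these arcs, and hence a point of $U$ equidistant from them. This gives a crosscut of diameter at most $2\rho$ that joins the two arcs and stays within $\rho$ of the bisector.

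Join its endpoints in $C_\delta$ by a continuum of diameter at most $r$. By Janiszewski's theorem, the union of the crosscut and this continuum encloses one of the two parts of $U$. Hence $d/2\le r+3\rho$. Since $r$ is arbitrary, components of diameter at least $\ep$ have inradius bounded below. Along a subsequence, each of them contains a fixed ball disjoint from $K$, so it is one of the $O_\delta$ above.

Finally, uniform convergence of disjoint loops preserves nesting. The statement about $\CLE$ follows from (G1).
\end{proof}

\subsection{The one-arm exponent}

\begin{proof}[Proof of Corollary~\ref{cor:arm}]
Call the probability in the statement $\pi_n$. It decreases with $n$, by (P2). Let $\pi(n,m)$ be the $\phi^0_{\Lambda_n}$-probability that a $\times$-path of height $0$ joins $\partial\Lambda_n$ to $\partial\Lambda_m$. Let $q(n,m)$ be the $\phi^0_{\Lambda_n}$-probability of a circuit of height $0$ in $\Lambda_m\setminus\Lambda_{m/2}$. Then
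\begin{equation}\label{eq:mult}
\pi(n,m/4)\,q(n,m)\,\pi_m\le\pi_n\le\pi(n,m)\,\pi_m .
\end{equation}
For the upper bound, condition on $|h|$ at the even vertices outside $\Lambda_m$ and use (P2). For the lower bound, (P2) shows that the outermost circuit of height $0$ in the annulus exists and is joined to $\partial\Lambda_n$ at height $0$ with probability at least $\pi(n,m/4)q(n,m)$. This event is determined by the heights on and outside the circuit. Inside it, (P2) bounds the probability of reaching the origin from below by $\pi_m$.

Fix $L$, put $n=Lm$ and let $m\to\infty$. By duality, Theorem~\ref{thm:loops} and Corollary~\ref{cor:shadow}, all limit points of $\pi(Lm,m)$ lie between the probabilities that the $\CLE$ carpet of $(-1,1)^2$ meets the centred boxes of half-sides $1/(2L)$ and $2/L$. These probabilities are $L^{-1/8+o(1)}$ as $L\to\infty$ \cite{SSW}. The same applies to $\pi(Lm,m/4)$.

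We claim that $\liminf_mq(Lm,m)\ge c(\log L)^{-2}$. By (P2) and Theorem~\ref{thm:cross}, it suffices to prove the following for each of four fixed rectangles $Q\subset(-1,1)^2$ forming a ring. With probability at least $c(\log L)^{-1/2}$, no cluster of $\Phi_{(-L,L)^2,0}$ crosses $Q^*$.

By Lemma~\ref{lem:local}, this event depends only on the field in $(-2,2)^2$. In $(-3,3)^2$, write the field as a zero-boundary field plus an independent harmonic function $u$. Let $\chi$ be a smooth cutoff supported in $(-3,3)^2$ and equal to $1$ on $(-2,2)^2$. The variance of $u(0)$ is $O(\log L)$, and the Dirichlet energy of $\chi(u-u(0))$ has mean bounded uniformly in $L$. By the Khatri--\v{S}id\'ak inequality, $\chi u$ has bounded energy with probability at least $c(\log L)^{-1/2}$. When $u=0$, our event has positive probability by Lemma~\ref{lem:RSW}(ii) and Theorem~\ref{thm:cross}. The Cameron--Martin formula now gives the claim.

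Iterating \eqref{eq:mult} along the powers of $L$, and then letting $L\to\infty$, gives $\log\pi_n/\log n\to-1/8$.
\end{proof}

\end{document}
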